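\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Hyperplanes, helicoids and the $\frac12$-property]{Hyperplanes, helicoids and an overdetermined heat equation in higher dimensions}
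\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Give temperature $1$ to a smooth domain $\Omega\subset\R^n$ with connected boundary $\Sigma$, and temperature $0$ to its complement. For which domains does $\Sigma$ stay at temperature $\frac12$ forever? Equivalently, which hypersurfaces bisect every ball centered on them? Cimmino asked this for $n=3$ in 1932, and Nitsche showed that only the plane and the helicoid do. For $n\geq4$ it was known that $\Sigma$ is minimal.

We prove that the area of $\Sigma$ in a ball of radius $r$ grows at a rate between $r^{n-1}$ and $r^n$, and that both extremes are rigid in every dimension. The first occurs only for the hyperplane. The second occurs exactly when $\Omega$ has finite inradius, and only for the product of a helicoid with $\R^{n-3}$. No assumption on curvature, topology or symmetry is made. In $\R^4$ we show that there are no other solutions. For $n\geq5$ the case of intermediate growth is left open.
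\end{abstract}

\maketitle

\section{Introduction}

\subsection{The $\frac12$-property and the main results}
Let $\Sigma\subset\R^n$ be a smooth, connected, properly embedded hypersurface, and let $\Omega_+=\Omega$ and $\Omega_-$ be the two components of its complement. The \emph{Cauchy temperature} of $\Omega$ is $u_C(t,\cdot)=e^{t\Delta}\chi_\Omega$, where $\Delta=\sum_j\partial_j^2$. Following Bisterzo and Savo \cite{BS}, we call $\Omega$ a \emph{$\frac12$-domain} if
\begin{equation}\label{half}
u_C(t,x)=\tfrac12\qquad\text{for all $t>0$ and $x\in\Sigma$.}
\end{equation}
The known examples are bounded by a hyperplane or, up to a similarity, by $\mathcal H\times\R^{n-3}$, where
\[
\mathcal H=\{x\in\R^3:\ x_1\cos x_3=x_2\sin x_3\}
\]
is the helicoid. We characterize both in all dimensions. Below, $B_r$ is the ball of radius $r$ about the origin and $|\cdot|$ denotes area.

\begin{theoremA}\label{A}
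For a $\frac12$-domain in $\R^n$ the following are equivalent:

a) $\Sigma$ is a hyperplane;

b) $\liminf_{r\to\infty}r^{1-n}|\Sigma\cap B_r|<\infty$;

c) $\limsup_{|x|\to\infty}\dist(x,\Sigma)/|x|>0$;

d) $\limsup_{t\to\infty}t^N|u_C(t,x)-\frac12|>0$ for some $x$ and some $N$.
\end{theoremA}

The boundary of a $\frac12$-domain is minimal, and entire minimal graphs satisfy b). So the Bernstein theorem for \eqref{half} holds in every dimension, although it fails for minimal graphs when $n\geq9$ \cite{BDG}.

Our main result is the following.

\begin{theoremA}\label{B}
For a $\frac12$-domain in $\R^n$ one has $|\Sigma\cap B_r|=O(r^n)$ as $r\to\infty$, and the following are equivalent:

a) $n\geq3$ and $\Sigma$ is similar to $\mathcal H\times\R^{n-3}$;

b) $\limsup_{r\to\infty}r^{-n}|\Sigma\cap B_r|>0$;

c) $\Omega$ does not contain arbitrarily large balls;

d) $\sup_x|u_C(t,x)-\frac12|\leq Ce^{-ct}$ for some $C,c>0$.
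\end{theoremA}

In the first open dimension the classification is complete.

\begin{theoremA}\label{Cfour}
A domain $\Omega\subset\R^4$ as above is a $\frac12$-domain if and only if $\Sigma$ is a hyperplane or is similar to $\mathcal H\times\R$.
\end{theoremA}

We expect the same list for all $n$, but we do not prove this. By Theorems \ref{A}--\ref{Cfour}, any further example would have $n\geq5$ and area growth strictly between $r^{n-1}$ and $r^n$. Its temperature would tend to $\frac12$ at each point faster than any power of $1/t$, without a uniform exponential rate.

\subsection{Uniform density and earlier work}
Condition \eqref{half} holds if and only if $\Sigma$ bisects the volume of each ball centered on it \cite{MPS,CSU}. In this form the problem goes back to Cimmino \cite{Ci}, and Nitsche \cite{Ni} solved it in $\R^3$. The link with the heat equation is due to Magnanini, Prajapat and Sakaguchi \cite{MPS}. The state of the Euclidean problem is recorded by Cavallina, Sakaguchi and Udagawa \cite[Theorem 1.2]{CSU}: $\Sigma$ is a line if $n=2$, a plane or a helicoid if $n=3$, and a minimal hypersurface if $n\geq4$. Bisterzo and Savo \cite{BS} gave a new proof of Nitsche's theorem and extended it to $\mathbb S^3$ and $\mathbb H^3$.

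These classifications are local. They extract a differential equation from an expansion at small radius or small time, and solve it in isothermal coordinates. A local argument cannot give Theorems \ref{A} and \ref{B}. Indeed, for $k\geq2$ consider the Simons cone and the Choe--Hoppe helicoid \cite{CH},
\[
\{\zeta\in\C^k:\ \Im\textstyle\sum\zeta_j^2=0\},\qquad
\{(\zeta,s)\in\C^k\times\R:\ \Im(e^{is}\textstyle\sum\zeta_j^2)=0\}.
\]
Each of their points is fixed by an isometry that exchanges the two sides, so they bisect all balls centered on them. They satisfy conditions b) of Theorems \ref{A} and \ref{B}, respectively, and are excluded only by their singularities.

\subsection{The strategy of proof}
We work at large times and in the complex domain. Set $f=\chi_{\Omega_+}-\chi_{\Omega_-}$.

If $e^{t\Delta}f$ decays only polynomially, its leading term is a polynomial vanishing on $\Sigma$. The next terms produce affine vector fields tangent to $\Sigma$, and these force $\Sigma$ to be a cone. This gives Theorem \ref{A}.

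In Theorem \ref{B}, the Fourier transform of $f$ vanishes near the origin. The starting point is that \emph{the normal lines of $\Sigma$ meet its complexification only at real points} (Theorem \ref{D}). In particular they cross $\Sigma$ transversally away from focal points. From this we find balls of radius comparable to $r$, at distance $O(r)$ from the origin, in which $\Sigma$ is a stack of almost flat sheets. The stack determines the lowest frequencies of $f$, and the theorem of supports shows that $\Sigma$ is exactly periodic. Each sheet is equidistant from its neighbors, which yields exponentially accurate identities in the stack; a uniqueness property of entire functions makes them exact. They show that the phase of $f$ has a nonzero limit at infinity, and the argument of Theorem \ref{A} then applies to the phase.

\subsection{Related results and methods}
Agranovsky and Quinto \cite{AQ} studied the sets on which all circular means of a compactly supported function vanish. Their method combines divisibility of polynomials with cancellation of singularities, and both ideas appear below. Complexification was used to exclude common nodal hypersurfaces of toral eigenfunctions by Bourgain and Rudnick \cite{BR}, and to bound nodal area by Donnelly and Fefferman \cite{DF}. The proof of Theorem \ref{D} is a computation of an FBI transform. The phase in Section \ref{end} is both harmonic and $\infty$-harmonic; such functions and their minimal hypersurfaces are studied in \cite{HT}.

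Theorem \ref{Cfour} uses the heat flow invariants of \cite{BS}, together with the splitting tensor of the nullity foliation. Hasanis, Savas-Halilaj and Vlachos \cite{HSV} used the latter to split complete minimal hypersurfaces of $\R^4$ with zero Gauss--Kronecker curvature, under a curvature bound that we do not need.

\subsection{Scheme of the paper}
Section \ref{prep} contains the preparatory results. Theorem \ref{A} is proved in Section \ref{poly}. For Theorem \ref{B}, we construct the stack in Section \ref{stack}, prove periodicity in Section \ref{periodic}, and conclude in Section \ref{end}. Section \ref{four} treats $\R^4$. The Appendix proves a lemma on plurisubharmonic functions.

\section{Preparatory results}\label{prep}

From now on $\Omega$ is a $\frac12$-domain, $\nu$ is the unit normal pointing into $\Omega$, and $S$ is the shape operator. We use freely that $\Sigma$ is minimal \cite{CSU,BS}, and we write $\Sigma_r=r^{-1}\Sigma$. For the monotonicity formula, the constancy theorem and Allard's theorems we refer to \cite{Si}.

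Put $u(t)=e^{t\Delta}f=2u_C(t)-1$. By the maximum principle and the Hopf lemma, $u(t)$ has the sign of $f$ and $\nabla u(t)\neq0$ on $\Sigma$. As $u(1)$ is entire, $\Sigma=\{u(1)=0\}$ is analytic. It lies in a single irreducible component $Z$ of the complex zero set of $u(1)$. Near $\Sigma$ that zero set coincides with $Z$, and every entire function vanishing on $\Sigma$ vanishes on $Z$.

Since $\Sigma$ bisects the balls centered on it, the convolution of $f$ with any radial Schwartz function vanishes on $\Sigma$. Thus the elements of
\[
\V=\{\beta(-\Delta)f:\ \beta\in C_c^\infty(\R)\text{ real}\}
\]
are entire, real and bounded on $\R^n$, and vanish on $Z$.

\subsection{Normal lines}

\begin{theoremA}\label{D}
If $y\in\Sigma$ and $\zeta\in\C\setminus\R$, then $y+\zeta\nu(y)\notin Z$.
\end{theoremA}

\begin{proof}
We may assume $y=0$, $\nu(y)=e_n$ and $\Im\zeta>0$. If $\zeta e_n\in Z$, then $u(t,\zeta e_n)=0$ for $t>0$, hence for $\Re t>0$. Put $\alpha=i/(2\zeta)$, so that $\Re\alpha>0$, and take $1/(4t)=k\alpha$. We obtain
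\[
\int_{\R^n}f(x)\,e^{ikx_n-k\alpha|x|^2}\,dx=0\qquad\text{for all }k>0.
\]
With an exponentially small error we can replace $f$ by $\sign(x_n-h(x'))$, where $h$ is smooth and compactly supported, $h(0)=0$ and $\nabla h(0)=0$. Two integrations by parts give, uniformly in $b\in\R$,
\[
\int_\R\sign(x_n-b)\,e^{ikx_n-k\alpha x_n^2}\,dx_n=\frac{2i}k\Big(e^{ikb-k\alpha b^2}+O(k^{-1/2})\Big).
\]
Set $x'=v/\sqrt k$, multiply by $k^{(n+1)/2}$ and let $k\to\infty$. By dominated convergence,
\[
\int_{\R^{n-1}}e^{\frac i2D^2h(0)(v,v)-\alpha|v|^2}\,dv=0.
\]
But a convergent Gaussian integral is never zero.
\end{proof}

\begin{corollary}\label{transversal}
Suppose that $(y,t)\mapsto y+t\nu(y)$ is a local diffeomorphism at $(y_0,t_0)$ and maps this point into $\Sigma$. Then the normal line of $y_0$ is transversal to $\Sigma$ there.
\end{corollary}

\begin{proof}
The function $G(y,t)=u(1,y+t\nu(y))$ has nonzero differential at $(y_0,t_0)$, and $G(y_0,\cdot)\not\equiv0$. If $\partial_tG(y_0,t_0)=0$, choose an analytic curve $y(s)$ through $y_0$ with $\partial_sG\neq0$. The equation $G(y(s),t)=0$ becomes $s=a(t-t_0)^j+\cdots$ with $a\neq0$ and $j\geq2$. For small real $s$ of a suitable sign it has nonreal roots near $t_0$, contrary to Theorem \ref{D}.
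\end{proof}

We will need families of normal lines that fill an open cone, even when the Gauss map is degenerate.

\begin{lemma}\label{fan}
Let $M\subset\R^m$ be a properly embedded analytic submanifold. Consider a point of its unit normal bundle near which the Gauss map $(a,v)\mapsto v$ has constant rank $k$. Then there are analytic maps $a(\sigma)$, $v(\sigma)$, defined near $\sigma_0\in\R^k$ and passing through this point, and linear isometries $E(\sigma):\R^{m-1-k}\to\R^m$ depending analytically on $\sigma$, such that:

(i) $v$ is an immersion, and the range of $E$ is orthogonal to $v$ and to the range of $dv$;

(ii) for every $b\in\R^{m-1-k}$, the point $a(\sigma)+E(\sigma)b$ lies in $M$, and $v(\sigma)$ is normal to $M$ there.
\end{lemma}

\begin{proof}
Let $(a(\sigma),v(\sigma))$ parametrize a transversal to the fibers of the Gauss map. The form $v\cdot da$ vanishes on the normal bundle, and so does its differential. Hence a vector $(\dot a,0)$ tangent to a fiber has $\dot a$ orthogonal to $v$ and to the range of $dv$. By dimension, each fiber is open in the affine space described in (ii). Since $M$ is closed and analytic, (ii) extends from small $b$ to all $b$.
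\end{proof}

We call the map
\[
X(\sigma,b,t)=a(\sigma)+E(\sigma)b+tv(\sigma)
\]
a \emph{fan} of $M$, with \emph{direction} $v(\sigma_0)$. Its rescalings $X_r(\sigma,b,t)=r^{-1}X(\sigma,rb,rt)$ converge to $X_\infty=E(\sigma)b+tv(\sigma)$. By (i), $X_\infty$ and the $X_r$ with $r$ large are biholomorphic on a fixed complex neighborhood of $(\sigma_0,0,1)$.

\subsection{Functions of exponential type}
The \emph{spectrum} $\spec g$ of a bounded function is the support of its Fourier transform. Suppose that $g\neq0$ has compact spectrum. Let $K(g)$ be the convex hull of $\spec g$ and $h_g$ its support function. If $g$ is real, $K(g)$ is symmetric. We recall two classical facts \cite[Theorem 4.3.3 and \S\S16.2--16.3]{Ho}:
\begin{gather}
K(g_1g_2)=K(g_1)+K(g_2),\label{supports}\\
r^{-1}\log|g(rz)|\longrightarrow h_g(-\Im z)\quad\text{in $L^1_{\rm loc}(\C^n)$ as $r\to\infty$.}\label{indicator}
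\end{gather}
The next lemma is also standard; a proof is in the Appendix.

\begin{lemma}\label{measure}
If plurisubharmonic functions converge in $L^1_{\rm loc}$, on an open subset of $\C^n$, to a continuous function, then their restrictions to $\R^n$ converge to it locally in measure.
\end{lemma}

Write $B(x,s)$ for real balls and $B^\C(x,s)$ for complex ones. Jensen's and Crofton's formulas give, for $G\not\equiv0$ holomorphic and $x$ real (see \cite[\S6]{DF}),
\begin{equation}\label{DF}
|\{G=0\}\cap B(x,s)|\leq C_ns^{n-1}\Big(1+\log\frac{\sup_{B^\C(x,4s)}|G|}{\sup_{B^\C(x,s)}|G|}\Big).
\end{equation}
Together with \eqref{indicator}, this shows that if $g\neq0$ is bounded, vanishes on $\Sigma$ and has spectrum in $\overline{B_\tau}$, then
\begin{equation}\label{upper}
\limsup_{r\to\infty}r^{-1}|\Sigma_r\cap B(x,s)|\leq C_n\tau s^n\qquad\text{for all $x$ and $s$.}
\end{equation}
Since $\V\neq0$, the bound $|\Sigma\cap B_r|=O(r^n)$ of Theorem \ref{B} follows.

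\begin{lemma}\label{gap}
Let $\lambda=\dist(0,\spec f)$. Each of the conditions b), c), d) of Theorem \ref{B} is equivalent to $\lambda>0$. In that case $\dist(\cdot,\Sigma)$ is bounded, and there is $c>0$ such that
\begin{equation}\label{lower}
\liminf_{r\to\infty}r^{-1}|\Sigma_r\cap B(x,s)|\geq cs^n\qquad\text{for all $x$ and $s$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda>0$. Cutting off the multiplier $e^{-t|\xi|^2}$ away from $\spec f$, we get
\begin{equation}\label{decay}
\|u(t)\|_\infty\leq C_\eps e^{-(\lambda^2-\eps)t}\qquad\text{for every }\eps>0,
\end{equation}
which gives d). Since $|u(t,x)|\geq\frac12$ when $\dist(x,\Sigma)\geq C\sqrt t$, d) implies that $\dist(\cdot,\Sigma)$ is bounded. This gives c) and, by monotonicity, \eqref{lower}. If c) holds, then half of the volume of any ball centered on $\Sigma$ lies within a fixed distance of $\Sigma$, and monotonicity gives b). Finally, if $\lambda=0$, then \eqref{upper} holds with every $\tau>0$, so b) fails.
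\end{proof}

\section{Polynomial decay and the hyperplane}\label{poly}

The argument of this section will be used twice, so we give it for any function $\phi:\R^m\to\C$ with $|\phi|=1$ a.e. Fix $\eps_0>0$. A real function $\beta\in C^\infty([0,\infty))$ is \emph{admissible} if it has compact support in $[0,\eps_0)$. Fix an admissible $\chi$ equal to $1$ on $[0,\eps_0/2]$, and set
\begin{equation}\label{U}
U(t)=e^{t\Delta}\chi(-\Delta)\phi.
\end{equation}
We say that $\phi$ \emph{decays slowly} if $\limsup_{t\to\infty}t^N|\partial^\alpha U(t,0)|>0$ for some $\alpha$ and $N$.

\begin{lemma}\label{slow}
(i) If $\phi(R\,\cdot)$ has a nonzero weak-$*$ limit along a sequence $R\to\infty$, then $\phi$ decays slowly.

(ii) If $\phi$ decays slowly, there are $t_j\to\infty$ and $a_j>0$ such that $U(t_j)/a_j$ converges locally uniformly to a nonzero polynomial.
\end{lemma}

\begin{proof}
The functions $U(R^2,R\,\cdot)=e^\Delta\chi(-\Delta/R^2)[\phi(R\,\cdot)]$, $R\geq1$, are locally uniformly bounded on $\C^m$. If $\phi(R\,\cdot)\rightharpoonup\phi_\infty\neq0$, they converge to $e^\Delta\phi_\infty$, which has a nonzero derivative at $0$. This proves (i).

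By the same bound, $U(t)$ differs from its Taylor polynomial of degree $L$ by $O(t^{-(L+1)/2})$ on compact sets. For (ii), take $L\geq\max(|\alpha|,2N)$, choose $t_j$ with $|\partial^\alpha U(t_j,0)|\geq ct_j^{-N}$, and divide by the norm of this Taylor polynomial.
\end{proof}

\subsection{Homogeneity}

\begin{proposition}\label{homogeneous}
Let $\phi=F/|F|$, where $F$ is a complex polynomial of degree $d\geq1$. Let $\I$ be the set of products $Fw$, with $w$ entire and real on $\R^m$. If $\beta(-\Delta)\phi\in\I$ for every admissible $\beta$, then $F$ is homogeneous about some point of $\R^m$.
\end{proposition}

\begin{proof}
The real vector space $\I$ is closed under locally uniform convergence on $\C^m$. Call an entire vector field $Y$, real on $\R^m$, \emph{tangent} if $YF\in\I$. Tangent fields form a closed space, and they map $\I$ into itself.

\smallskip\noindent\textbf{Step 1: the limit profile.}
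Write $U(t)=Fw(t)$. Let $F_d$ be the part of $F$ of degree $d$, and put $\phi_\infty=F_d/|F_d|$ and $U_\infty=e^\Delta\phi_\infty$. Then $U(R^2,R\,\cdot)\to U_\infty$ and $R^{-d}F(R\,\cdot)\to F_d$. By the maximum principle,
\[
W_R:=R^dw(R^2,R\,\cdot)\longrightarrow W=U_\infty/F_d
\]
locally uniformly on $\C^m$. Let $W=c+q_1+q_2+\cdots$ be the expansion in homogeneous polynomials.

We claim that $c\neq0$. Otherwise all derivatives of $U_\infty$ of order at most $d$ vanish at $0$. Then $\phi_\infty e^{-|x|^2/4}$ annihilates all polynomials of degree at most $d$, which is false for $\overline{F_d}$.

Since $\phi_\infty$ is invariant under dilations, $x\cdot\nabla U_\infty+2\Delta U_\infty=0$. The terms of degree $d$ give
\begin{equation}\label{euler}
d\,cF_d+2\Delta(F_dq_2)=0.
\end{equation}
Hence the real symmetric matrix $M=D^2q_2$ is not zero.

\smallskip\noindent\textbf{Step 2: a first tangent field.}
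We have $R^dU(R^2,x)=F(x)W_R(x/R)\to cF(x)$, and $\Delta U(t)\in\I$. So $\Delta F\in\I$, and $\Delta F=0$ by degree. It follows that
\begin{equation}\label{criterion}
Fw'\in\I\ \text{ and }\ \Delta(Fw')\in\I\quad\Longrightarrow\quad\nabla w'\text{ is tangent.}
\end{equation}
In particular the fields
\[
R^2\nabla[W_R(x/R)]=R\nabla W_R(0)+Mx+o(1)
\]
are tangent. The sum of the space of tangent fields and the finite-dimensional space of constant fields is closed. Therefore $Mx+b$ is tangent for some $b\in\R^m$.

\smallskip\noindent\textbf{Step 3: more tangent fields.}
Suppose that $Y=Hx+b$ is tangent, with $H$ symmetric. By degree, $YF=\mu F$ with $\mu\in\R$. So the flow of $Y$ preserves $\phi$, and $Y\phi=0$. With $\Delta_H=\sum H_{ij}\partial_i\partial_j$, the Fourier transform gives
\begin{equation}\label{commute}
Y\beta(-\Delta)\phi=2\Delta_H\beta'(-\Delta)\phi.
\end{equation}
For admissible $\beta$ the left side is in $\I$. Every admissible function is the derivative of another one, so $\Delta_H\beta(-\Delta)\phi\in\I$ for all admissible $\beta$. By \eqref{commute} again, $\Delta YU(t)\in\I$.

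Since $YU=F(\mu w+Yw)$, \eqref{criterion} shows that $\nabla(Yw)$ is tangent. The rescalings $R^d(Yw)(R^2,R\,\cdot)$ converge to $Hx\cdot\nabla W$, whose quadratic part is $Hx\cdot Mx$. As in Step 2, $(HM+MH)x+b'$ is tangent for some $b'$.

By induction, every $M^j$ with $j\geq1$ is the linear part of a tangent affine field. The orthogonal projection $\Pi$ onto the range of $M$ is a linear combination of these powers. Hence
\[
(\Pi x+b)\cdot\nabla F=\mu F
\]
for some $b\in\R^m$ and $\mu\in\R$.

\smallskip\noindent\textbf{Step 4: $\mu=d$.}
We have $\Pi x\cdot\nabla F_d=\mu F_d$. As in \eqref{commute}, it follows that $\Pi x\cdot\nabla U_\infty+2\Delta_\Pi U_\infty=0$. The terms of degree $d-2$ and $d$ give
\[
\Delta_\Pi F_d=0,\qquad \mu cF_d+2\Delta_\Pi(F_dq_2)=0.
\]
Now $q_2$ depends only on $\Pi x$, so $(\Delta-\Delta_\Pi)(F_dq_2)=q_2(\Delta-\Delta_\Pi)F_d=0$. Comparison with \eqref{euler} gives $\mu=d$.

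Move the origin so that $\Pi b=0$, and let $F^{(j)}$ be the part of $F$ of degree $j$ in the variable $\Pi x$. Then $b\cdot\nabla F^{(j)}=(d-j)F^{(j)}$. As $b\cdot\nabla$ lowers degrees, $F^{(j)}=0$ for $j\neq d$. Since $\deg F=d$, the polynomial $F=F^{(d)}$ is homogeneous.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Clearly a) implies the other conditions. Conversely, take $\phi=f$. Under b), the functions $f(R\,\cdot)$ are bounded in $BV(B_1)$ along a sequence, so they have a limit of modulus one there. Under c), they equal the same constant $\pm1$ on a fixed ball, along a sequence. In both cases $f$ decays slowly. Under d) the same is true with origin at $x$, since $u(t)-U(t)$ is exponentially small.

By Lemma \ref{slow}(ii), a nonzero polynomial vanishes on $\Sigma$, hence on $Z$. Thus $Z$ is the zero set of an irreducible polynomial $F$. We can take $F$ real, as $Z$ is invariant under conjugation. Every entire function vanishing on $\Sigma$ is divisible by $F$.

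In particular $u(1)=Fw$. Since $u(1)\neq0$ off $\Sigma$ and $\nabla u(1)\neq0$ on $\Sigma$, the function $w$ has no real zeros. So the real zero set of $F$ is $\Sigma$, we have $\nabla F\neq0$ there, and $f=F/|F|$ after a change of sign of $F$. By Proposition \ref{homogeneous}, $F$ is homogeneous about a point. This point lies on $\Sigma$, where $\nabla F\neq0$, so $\deg F=1$.\qed

\section{A large stack of flat sheets}\label{stack}

In Sections \ref{stack}--\ref{end} we assume $\lambda>0$. If $\Sigma=\Sigma'\times\R$, then $\Sigma'$ bounds a $\frac12$-domain with the same $\lambda$. So we may also assume that $\Sigma$ is not such a cylinder. The aim of this section is the following.

\begin{proposition}\label{flat}
There are a ball $B\subset\R^n$ and a sequence $r\to\infty$ along which the second fundamental form of $\Sigma_r$ is uniformly bounded in $B$.
\end{proposition}

We will pass to subsequences without further notice.

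\subsection{Choice of a fan}
Fix $g\in\V\setminus\{0\}$, and write $K=K(g)$, $h=h_g$. A compact convex set $K'$ is a \emph{summand} of $K$ if $K=K'+K''$ with $K''$ compact and convex. Equivalently, $h$ minus the support function of $K'$ is convex.

\begin{lemma}\label{direction}
There is a fan of $\Sigma$ whose direction $\nu_0$ has this property: every summand of $K$ of zero width in the direction $\nu_0$ is a point.
\end{lemma}

\begin{proof}
Let $K'$ be a summand of dimension $j\geq1$, and let $L$ be the linear space parallel to it. For each $y\in L^\perp$, the subdifferential of $h$ at $y$ has dimension at least $j$. For any convex function, the set of such points has $\sigma$-finite $(n-j)$-dimensional measure \cite{AK}. Hence only countably many spaces $L$ occur, and the directions to be avoided lie in countably many hyperplanes.

Suppose that these hyperplanes contain the normals of an open piece of $\Sigma$ on which the Gauss map has constant rank. By Baire's theorem and analyticity, one of them contains all normals of $\Sigma$. Then $\Sigma$ is a cylinder, which we have excluded.
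\end{proof}

Fix this fan, and write $p=(\sigma,b)$. Let $Q=D\times J$ be a small box centered at $(\sigma_0,0,1)$, where $D\subset\R^{n-1}$ is a ball and $J$ is an interval. Let $Q'=D'\times J'\Subset Q$ be a concentric box. For large $r$ we use $(p,t)$ as coordinates on $X_r(Q)$, and identify this set with $Q$. The segments $\{p\}\times J$ lie on normal lines of $\Sigma_r$, and their unit tangent is $\nabla t$. They are transversal to $\Sigma_r$ by Corollary \ref{transversal}. We take $J$ so short that
\begin{equation}\label{short}
n\,|t-1|\,|D^2t|\leq\tfrac12\qquad\text{on $Q$, for all large $r$.}
\end{equation}

\subsection{Counting the crossings}
Let $N_r(p)$ be the number of points of $\Sigma_r$ on $\{p\}\times J'$.

\begin{lemma}\label{crossings}
$\liminf_{r\to\infty}r^{-1}\int_{D'}N_r(p)\,dp>0$.
\end{lemma}

\begin{proof}
Normalize $dd^c$ so that $dd^c\log|G|$ is the divisor of $G$. Put
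\[
T_r=r^{-1}[r^{-1}Z],\qquad T_g=dd^c\,h(\Im z).
\]
Recall that a closed positive $(1,1)$-current on a ball has a plurisubharmonic potential on any smaller ball, with $L^1$ norm bounded by a constant times the mass. The potentials of $T_r$ have the form $r^{-1}\log|G_r|$ with $G_r$ holomorphic.

\smallskip\noindent\textbf{Step 1: a compact class of currents.}
Since $g$ vanishes on $Z$, \eqref{indicator} shows that the $T_r$ have locally bounded mass, and that any limit $T$ satisfies the first inequality in
\begin{equation}\label{class}
T\leq T_g,\qquad\|T\|\big(\overline{B^\C(x,s)}\big)\geq cs^{2n-1}\quad(x\in\R^n,\ s>0).
\end{equation}
The second follows from \eqref{lower} and from \eqref{DF} applied to $G_r$.

Let $\T$ be the set of closed positive $(1,1)$-currents satisfying \eqref{class}. It is convex and weakly compact. It is invariant under real translations, and under the dilations that act on potentials by $\psi\mapsto s^{-1}\psi(s\,\cdot)$.

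If $\psi$ is a local potential of an element of $\T$, then $h(\Im z)$ is the sum of $\psi$ and another plurisubharmonic function. Both are upper semicontinuous, so both are continuous. By Hartogs' lemma applied to both, $L^1_{\rm loc}$ convergence of such potentials is locally uniform.

\smallskip\noindent\textbf{Step 2: harmonicity along the fan.}
Suppose that the lemma is false. Then along a sequence $N_r(p)/r\to0$ for a.e.\ $p\in D'$, and $T_r\to T\in\T$. Choose potentials $\psi_r\to\psi$ on a large ball. Let $J^\C$ be the disc with diameter $J'$.

Apply Lemma \ref{measure} to the functions $(p,t)\mapsto\psi_r(X_r(p,t+is))$, for each small real $s$. By Fubini's theorem, $\psi_r\circ X_r\to\psi\circ X_\infty$ in measure on $D'\times J^\C$. So for a.e.\ $p$ the subharmonic functions $\psi_r(X_r(p,\cdot))$ converge a.e., and hence in $L^1_{\rm loc}(J^\C)$, to $\psi(X_\infty(p,\cdot))$.

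By Theorem \ref{D} and transversality, the zeros of $G_r(X_r(p,\cdot))$ in $J^\C$ are real and simple. Thus the Riesz mass of $\psi_r(X_r(p,\cdot))$ is $N_r(p)/r$. It follows that $\psi(X_\infty(p,\cdot))$ is harmonic for a.e.\ $p\in D'$, and for all $p\in D'$ by continuity.

\smallskip\noindent\textbf{Step 3: a forbidden summand.}
Blow up $T$ at the point $X_\infty(\sigma_0,0,1)=\nu_0$. The lines of the fan become parallel. By Step 1, we obtain an element of $\T$ whose potentials are harmonic on every line $x+\C\nu_0$ with $x\in\R^n$. Average its real translates over larger and larger cubes, and take a limit. This gives $T'\in\T$ with the same property and invariant under real translations.

The coefficients $T'_{j\bar k}$ depend only on $y=\Im z$. As $T'$ is closed, $\partial_{y_l}T'_{j\bar k}$ is symmetric in $j,k,l$. So the antisymmetric part of $(T'_{j\bar k})$ is constant. It vanishes, because $0\leq T'\leq T_g$ and the coefficients of $T_g$ are homogeneous of degree $-1$. Hence $T'=dd^c\,h'(\Im z)$, where $h'$ and $h-h'$ are convex and $h'$ is affine on $\R\nu_0$.

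The limit of $s^{-1}h'(s\,\cdot)$ as $s\to\infty$ is therefore the support function of a summand of $K$ of zero width in the direction $\nu_0$. By the mass bound in \eqref{class}, this summand is not a point. This contradicts Lemma \ref{direction}.
\end{proof}

\subsection{Proof of Proposition \ref{flat}}
Call a component of $\Sigma_r\cap Q$ a \emph{sheet}. A sheet separates $Q$, and $\nu\cdot\nabla t$ has constant sign on it. So it meets each segment $\{p\}\times J$ at most once. The \emph{flux} of a piece of a sheet is the measure of its projection to $D$. It is the integral of $|\nu\cdot\nabla t|$ against a smooth positive weight that converges as $r\to\infty$.

Sheets of bounded area converge to stationary integral varifolds, and the flux passes to the limit. The flux of a limit over any ball $D_1\subset D$ is at most the measure of $D_1$. Consequently,
\begin{itemize}
\item[$(*)$] a limit has multiplicity one wherever it has a tangent plane transversal to the segments.
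\end{itemize}

\smallskip\noindent\textbf{Step 1: many good sheets.}
The total area of the sheets is $O(r)$. By monotonicity, only $O(r)$ of them meet $Q'$. Each has bounded flux, and their total flux in $Q'$ is at least $cr$ by Lemma \ref{crossings}. Hence, for suitable $c_1,C_1>0$, at least $c_1r$ sheets have flux at least $c_1$ in $Q'$ and area at most $C_1$. Call these \emph{good}.

A limit of good sheets has positive flux in $\overline{Q'}$, so it has a transversal tangent plane at some point there. By $(*)$ and Allard's regularity theorem, the convergence is smooth near that point. Arguing by contradiction, we find $\delta>0$ such that, for large $r$, every good sheet contains a graph $t=\tau(p)$ over a ball of radius $\delta$, with $\|\tau\|_{C^3}\leq1/\delta$ and at distance at least $\delta$ from $\partial Q$.

A fixed proportion of these graphs are defined over one smaller ball $D_0$. Their counting measures, divided by $r$, converge to a nonzero measure on a compact subset of $C^2(\overline{D_0})$. Choose $\tau_0$ in its support. Then for every $\eps>0$ and all large $r$, at least $c(\eps)r$ sheets are graphs over $D_0$ with $|\tau-\tau_0|<\eps$. Let $\tau_r^-$ and $\tau_r^+$ be the lowest and the highest of these graphs.

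\smallskip\noindent\textbf{Step 2: the sheets in between.}
By transversality, the part of $\Sigma_r$ between $\tau_r^-$ and $\tau_r^+$ is a union of graphs $\Gamma$ over the whole of $D_0$. Take $0\leq\eta\in C_c^\infty(D_0)$ and put $\omega=\nu\cdot\nabla t$. The first variation of $\Gamma$ along $\eta(p)(t-1)\nabla t$ vanishes. Since $\nabla\eta\cdot\nabla t=0$, this reads
\[
\int_\Gamma\Big(\eta(1-\omega^2)-(t-1)\,\omega\,\nu\cdot\nabla\eta+\eta\,(t-1)\dv_\Gamma\nabla t\Big)=0.
\]
By \eqref{short} and the bound on the flux,
\[
\int_\Gamma\eta\leq C(\eta)\int_\Gamma|\omega|\leq C'(\eta).
\]

We claim that, for some fixed $\eps$, all these graphs have uniformly bounded $C^2$ norm over $\frac12D_0$ when $r$ is large. If not, take a sequence of counterexamples with $\eps\to0$ and $r\to\infty$. Its limit is a nonzero stationary integral varifold supported in the graph of $\tau_0$. By the constancy theorem and $(*)$, it is this graph with multiplicity one. Allard's theorem then gives a contradiction.

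\smallskip\noindent\textbf{Step 3: the stack has positive thickness.}
Fix this $\eps$. The area of $\Sigma_r$ between $\tau_r^-$ and $\tau_r^+$ over $\frac12D_0$ is at least $cr$. By \eqref{upper}, its area in the $s$-neighborhood of a fixed $C^1$ graph is at most $Csr$ for large $r$. So $\tau_r^-$ and $\tau_r^+$ have different limits on $\frac12D_0$. Any ball $B$ compactly contained between the two limit graphs has the required property.\qed

\section{Periodicity}\label{periodic}

Let $x_0$ be the center of $B$. As $\dist(\cdot,\Sigma)$ is bounded, there are points of $\Sigma_r$ tending to $x_0$. Let $e$ be a limit of their normals. Disjoint hypersurfaces of bounded curvature are almost parallel where they are close. So in a smaller ball about $x_0$, the hypersurface $\Sigma_r$ consists of ordered graphs over $e^\perp$, whose slopes are as small as we wish if the ball is small. We refer to these graphs as \emph{the stack}. They solve the minimal surface equation with uniform bounds. By analytic regularity \cite{Mo}, they extend holomorphically, with uniform bounds, to a fixed complex ball.

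\subsection{The lowest frequencies}
Let $\lambda_\pm^2$ be the bottom of the Dirichlet spectrum of $\Omega_\pm$.

\begin{lemma}\label{segment}
We have $\lambda_+=\lambda_-=\lambda$, and the segment $[-\lambda e,\lambda e]$ is a summand of $K(g)$ for every $g\in\V\setminus\{0\}$.
\end{lemma}

\begin{proof}
Comparing $|u|$ with first eigenfunctions of bounded subdomains, we see from \eqref{decay} that $\lambda_\pm\geq\lambda$. Let $\kappa$ be the harmonic mean of $\lambda_+$ and $\lambda_-$, and let $0<\kappa'<\kappa$.

At the original scale, consecutive sheets of the stack have curvature $O(1/r)$, so the region between them converges to a slab. Its width is at most $\pi/\lambda_+$ or $\pi/\lambda_-$, alternately. Hence, near $x_0$ and for large $r$, any two consecutive gaps of $\Sigma_r$ on the line $x_0+\R e$ have total length at most $2\pi/(\kappa'r)$. We can therefore give the sheets weights in $[0,1]$ so that $r^{-1}$ times their weighted counting measure on this line tends to $\kappa'/\pi$ times length.

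The weighted sum of the complexified sheets, divided by $r$, is at most $T_r$. Let $r\to\infty$, and then blow up at $x_0$. The sheets become the complex hyperplanes $e\cdot z=s$, $s\in\R$, and we obtain
\[
dd^c\big(\kappa'|e\cdot\Im z|\big)=\frac{\kappa'}\pi\int_\R[e\cdot z=s]\,ds\leq dd^c\,h_g(\Im z).
\]
Letting $\kappa'\to\kappa$, we see that $[-\kappa e,\kappa e]$ is a summand of $K(g)$. We can choose $g$ with spectrum in a ball of radius arbitrarily close to $\lambda$. So $\kappa\leq\lambda$, which forces $\lambda_\pm=\kappa=\lambda$.
\end{proof}

After a similarity, we assume $\lambda=1$ and $e=e_n$. We write $x=(x',x_n)$, with $x'\in\R^m$ and $m=n-1$.

Let $g\in\V\setminus\{0\}$ have spectrum in $\{|\xi|^2\leq1+\eps\}$, and write $K(g)=[-e,e]+K'$. Any $\eta\in K'$ satisfies $|\eta\pm e|^2\leq1+\eps$, so $|\eta|^2\leq\eps$. Since $|\xi|\geq1$ on $\spec g$, this set lies within $2\sqrt\eps$ of $\{e,-e\}$. For small $\eps$ we can thus write
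\[
g=\Re(e^{ix_n}g_+),\qquad g_+\text{ bounded},\quad\spec g_+\subset\overline{B_{2\sqrt\eps}}.
\]

\begin{lemma}\label{low}
There is $\eps_0>0$ such that, if $g,\tilde g\in\V$ have spectrum in $\{|\xi|^2<1+\eps_0\}$, then $g_+\overline{\tilde g_+}$ is real and $g_+$ does not depend on $x_n$.
\end{lemma}

\begin{proof}
On $\Sigma$, both $e^{ix_n}g_+$ and $e^{ix_n}\tilde g_+$ are purely imaginary. So $\Im(g_+\overline{\tilde g_+})$ vanishes on $\Sigma$, and its spectrum lies in the ball of radius $4\sqrt{\eps_0}$. By \eqref{upper} and \eqref{lower}, it vanishes identically if $\eps_0$ is small.

For nonzero $g,\tilde g$, formula \eqref{supports} now shows that $K(g_+)-K(\tilde g_+)$ is symmetric about $0$. We can choose $\tilde g$ with $K(\tilde g_+)$ in an arbitrarily small ball about $0$. Hence $K(g_+)$ is symmetric.

Let $\xi_0\in\spec f$ be near $e$, with $|\xi_0|^2<1+\eps_0$. Let $\Lambda$ be the part of $\spec f\cap\{|\xi|=|\xi_0|\}$ near $e$. Take $g=\beta(-\Delta)f$, where $\beta(|\xi_0|^2)\neq0$ and the support of $\beta$ shrinks to this point. Then $K(g_+)$ converges to the convex hull of $\Lambda-e$, which is therefore symmetric. As $\Lambda$ lies on a sphere, the extreme points of this hull are exactly the points of $\Lambda-e$. So $2e-\xi_0\in\Lambda$. The equality $|2e-\xi_0|=|\xi_0|$ gives $\xi_0\cdot e=1$.

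Thus every $g_+$ as in the statement has spectrum in $e^\perp$. Being bounded, it does not depend on $x_n$.
\end{proof}

\subsection{The phase and the axis}
We use this $\eps_0$ in the definition of admissible functions.

\begin{proposition}\label{phase}
There are a nonempty, properly embedded analytic submanifold $A\subset\R^m$ of codimension two, and an analytic map $\phi:\R^m\setminus A\to\mathbb S^1\subset\C$, such that
\[
\Sigma=(A\times\R)\cup\{\Re(e^{ix_n}\phi(x'))=0\}.
\]
For admissible $\beta$, the functions $U_\beta=\beta(-\Delta)\phi$ are pointwise real multiples of $\phi$ off $A$, and their common zero set is $A$. At each point of $A$, the map $U(t)$ of \eqref{U} has real rank two for large $t$.
\end{proposition}

\begin{proof}
Extend each admissible $\beta$ smoothly to the left of $0$, with $\chi=1$ on $[-1,0]$. By Lemma \ref{low} we can define $U_\beta$ by
\[
\beta(-\Delta-1)f=\tfrac4\pi\Re\big(e^{ix_n}U_\beta(x')\big).
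\]
Let $A$ be the common zero set of the $U_\beta$, and let $U(t)$ correspond to $\beta(s)=e^{-ts}\chi(s)$. Then
\begin{equation}\label{dominant}
e^tu(t)=\tfrac4\pi\Re\big(e^{ix_n}U(t)\big)+O(e^{-\eps_0t/3})\qquad\text{in }C^1(\R^n).
\end{equation}

Since $\lambda_\pm=1$, the connected sets $\Omega_\pm$ contain bounded smooth subdomains with first eigenvalue less than $1+\eps_0/4$. They can be chosen to contain a given point, or to have a given compact piece of $\Sigma$ in their boundary. Compare $|u|$ with their first eigenfunctions and use the Hopf lemma. Locally uniformly, for $t\geq1$, we get
\[
e^t|u(t)|\geq ce^{-\eps_0t/4}\ \text{ off }\Sigma,\qquad e^t|\nabla u(t)|\geq ce^{-\eps_0t/4}\ \text{ on }\Sigma.
\]
So the first term in \eqref{dominant} dominates. At each point off $\Sigma$ we have
\[
f=\sign\Re\big(e^{ix_n}U(t)\big)\qquad\text{for large }t.
\]

In particular $A\times\R\subset\Sigma$. If $x'\notin A$, the vertical line over $x'$ is not contained in $\Sigma$, and the numbers $U_\beta(x')$ span one real line by Lemma \ref{low}. Hence $U(t,x')/|U(t,x')|$ is defined and independent of $t$ for large $t$; call it $\phi(x')$. Then $f=\sign\Re(e^{ix_n}\phi)$, which gives the formula for $\Sigma$. Locally $\phi=\pm U(t)/|U(t)|$, and the sign is locally constant because $f$ is so off $\Sigma$. Thus $\phi$ is analytic. Expanding $f$ in a Fourier series in $x_n$, we find $U_\beta=\beta(-\Delta)\phi$.

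Let $a\in A$. For large $t$, the gradient bound gives $\Re(e^{ix_n}\nabla U(t,a))\neq0$ for all $x_n$. So $U(t)$ has rank two at $a$. Near $a$, its zero set is a submanifold of codimension two containing $A$. The function $\phi^2=U(t)/\overline{U(t)}$ has no limit at any point of this submanifold, which therefore coincides with $A$ near $a$.

Finally, if $A$ were empty, $\phi$ would have a global argument and $\Sigma$ would be disconnected.
\end{proof}

\section{End of proof of Theorem \ref{B}}\label{end}

Write locally $\phi=e^{i\Phi}$. Off $A\times\R$, the hypersurface $\Sigma$ is the union of the graphs
\[
x_n=\tfrac\pi2-\Phi(x')+j\pi,\qquad j\in\mathbb Z,
\]
and its normal is parallel to $(\nabla\Phi,1)$.

\subsection{The equidistance identity}

\begin{lemma}\label{equidistant}
Let $\Gamma$ be one of these local graphs, and let $\rho$ be the signed distance from $\Gamma$. Then
\begin{equation}\label{odd}
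\rho(q+se)+\rho(q-se)=0\qquad\text{for $q\in\Gamma$ and small $s$.}
\end{equation}
\end{lemma}

\begin{proof}
We first work in the stack, at the original scale. It does not meet $A\times\R$, where the normal is horizontal. So it consists of the translates $\Gamma_j=\Gamma+j\pi e$ of one graph $\Gamma$, which we take at bounded distance from $rx_0$. Let $\delta>0$ be small and fixed, and let $q\in\Gamma\cap B(rx_0,\delta r)$. The squared distance from $q$ is strictly convex on each sheet, within $B(q,4\delta r)$. Put $d_j=\dist(q,\Gamma_j)$.

For $0<R<2\delta r$ we have $\int_{B(q,R)}f=0$. This integral is a smooth function of $R$, accounting for $\Gamma_0$, plus the sum over $j\neq0$ of $\pm2$ times the volume of the cap cut off by $\Gamma_j$. That volume is zero for $R\leq d_j$, is comparable to $(R-d_j)^{(n+1)/2}$ just after $d_j$, and is smooth for $R>d_j$. So it is singular exactly at $d_j$.

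The singularities must cancel. The sequences $d_1,d_2,\dots$ and $d_{-1},d_{-2},\dots$ are strictly increasing, so $d_j=d_{-j}$ in this range. In other words, the function
\[
\mathcal E(s)=\rho(q+se)+\rho(q-se)
\]
vanishes at all $s\in\pi\mathbb Z$ with $|s|\leq\delta r$.

By the uniform analyticity of the stack, $\mathcal E$ is holomorphic and $O(r)$ in the disc $|s|\leq\delta r$. Dividing by the Blaschke factors of its zeros in $|s|\leq\delta r/4$, we get $|\mathcal E(s)|\leq e^{-cr}$ for $|s|\leq1$ and large $r$. Hence $\partial_n^{2k}\rho(q)=O(e^{-cr})$ for each fixed $k$, uniformly in $q$.

Solving $|\nabla\rho|=1$ by a power series in the vertical variable shows that, on any of our graphs,
\[
\partial_n^{2k}\rho=(1+|\nabla\Phi|^2)^{-N_k/2}P_k,
\]
where $P_k$ is a universal polynomial in the derivatives of $\Phi$ of positive order. Fix $U=U_\beta\not\equiv0$. Then $\nabla\Phi=\Im(\overline U\nabla U)/|U|^2$. So for large $L$, the function $|U|^{2L}P_k$ is a polynomial in $U$, $\overline U$ and their derivatives. It is therefore bounded on $\R^m$, with compact spectrum.

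Along a sequence $r\to\infty$, this function is $O(e^{-cr})$ on the dilates by $r$ of a fixed ball. By \eqref{indicator} and Lemma \ref{measure}, it vanishes identically. Thus every $P_k$ vanishes on $\R^m\setminus A$, and \eqref{odd} follows by analyticity.
\end{proof}

\begin{lemma}\label{ruled}
The function $\Phi$ is harmonic. On each line that meets $A$ orthogonally, $\phi^2$ is constant off $A$.
\end{lemma}

\begin{proof}
By \eqref{odd}, $\partial_n^2\rho=0$ on $\Gamma$, which means $D^2\Phi(\nabla\Phi,\nabla\Phi)=0$. The minimal surface equation then reduces to $\Delta\Phi=0$.

Put $\nu_\pm=\nabla\rho(q\pm se)$ and $N=\nabla\rho(q)$. Differentiating \eqref{odd} in $s$ gives $\nu_+\cdot e=\nu_-\cdot e$. Differentiating in $q$ shows that $\nu_+$ and $\nu_-$ have opposite components along $T_q\Gamma$. They are unit vectors close to $N$, so $\nu_++\nu_-=2(\nu_+\cdot N)N$. Hence
\[
\nu_+\cdot e=(\nu_+\cdot N)(N\cdot e).
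\]
Write $q+se=y+t\nu(y)$ with $y\in\Gamma$, so that $\nu_+=\pm\nu(y)$, and let $\nu(y)=(\nu',\nu_n)$. The last identity becomes $\nu'\cdot\nabla\Phi=\nu_n|\nabla\Phi|^2$ at the point $y'+t\nu'$. For any $U=U_\beta$ this gives
\[
|U|^2\,\nu'\cdot\Im(\overline U\nabla U)=\nu_n\,|\Im(\overline U\nabla U)|^2\qquad\text{at }y'+t\nu'.
\]
Both sides are analytic in $(y,t)$ on the connected manifold $\Sigma\times\R$, so the identity holds everywhere.

Take $y=(a,x_n)$ with $a\in A$, and choose $U$ of rank two at $a$. Then $\nu_n=0$, and $\nu'$ is parallel to $\Re(e^{ix_n}\nabla U(a))$. As $x_n$ varies, we obtain every normal line $a+\R v$ of $A$ at $a$. Along it, $U$ has isolated zeros and $\Im(\overline U\partial_vU)=0$. So the meromorphic function $U/\overline U=\phi^2$ is constant on the line.
\end{proof}

\subsection{The phase at infinity}

\begin{lemma}\label{blowdown}
The phase $\phi$ decays slowly.
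\end{lemma}

\begin{proof}
Let $X(\sigma,b,t)$ now be a fan of $A$ in $\R^m$. By Lemma \ref{ruled},
\begin{equation}\label{theta}
\phi^2(X(\sigma,b,t))=e^{2i\theta(\sigma,b)}\qquad\text{off }A.
\end{equation}
Locally, the right side is $\partial_vU/\overline{\partial_vU}$ at the foot of the line, for some $U$ of rank two there. So $\theta$ can be chosen real analytic for $\sigma$ near $\sigma_0$ and all $b$. We show that it does not depend on $b$.

Fix $\sigma$. As $R\to\infty$, the maps
\[
(s,b,\tau)\longmapsto X(\sigma+s/R,\,b,\,R+\tau)-Rv(\sigma)
\]
converge smoothly on compact sets to the affine isomorphism $a+dv(s)+Eb+\tau v$. Also $\theta(\sigma+s/R,b)\to\theta(\sigma,b)$. Since $\Phi$ is harmonic and $E$ is an isometry onto the orthogonal complement of $v$ and the range of $dv$, the function $\theta(\sigma,\cdot)$ is harmonic on the whole $b$-space. So it extends to an entire function of $b$.

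Choose $U_j=U_{\beta_j}\not\equiv0$ with spectra shrinking to $\{0\}$. The image of $X$ has interior points. So for a.e.\ $(\sigma,t)$, no $U_j$ vanishes identically on the affine space $X(\sigma,\cdot,t)$. On this space, $e^{2i\theta}=U_j/\overline{U_j}$. An entire quotient of functions of exponential type at most $\eps$ has type at most $C\eps$. Thus $e^{2i\theta(\sigma,\cdot)}$ has exponential type zero. It has no zeros, so it is constant. By continuity, $\theta=\theta(\sigma)$ for all $\sigma$ near $\sigma_0$.

The maps $X_R^{-1}$ converge uniformly on a fixed ball about $v(\sigma_0)$. By \eqref{theta}, on this ball $\phi(R\,\cdot)=\pm e^{i\theta}\circ X_R^{-1}$. The sign is constant, because a submanifold of codimension two does not disconnect a ball. So $\phi(R\,\cdot)$ has a nonzero weak-$*$ limit, and Lemma \ref{slow}(i) applies.
\end{proof}

\subsection{Conclusion}
By Lemmas \ref{blowdown} and \ref{slow}(ii), there is a nonzero polynomial $P$ such that $P\overline\phi$ is real. Divide $P$ by the greatest common divisor of $\Re P$ and $\Im P$. We get a polynomial $F$, coprime to $\overline F$, such that $F\overline\phi$ is real.

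The real zero set of $F$ has codimension at least two, so the complement of its union with $A$ is connected. After a change of sign, $\phi=F/|F|$. Here $F$ is not constant, since $\phi^2$ has no limit at points of $A$. The identity $U_\beta\overline F=\overline{U_\beta}F$ extends holomorphically to $\C^m$. It shows that $F$ divides $U_\beta$, with a quotient that is real on $\R^m$.

By Proposition \ref{homogeneous}, $F$ is homogeneous about a point, which we take as the origin. All $U_\beta$ vanish there, so $0\in A$. Some $U(t)=Fw$ has rank two at $0$. Hence $F$ is linear, of real rank two.

Finally,
\[
0=\Delta\Phi=-\Im\frac{\nabla F\cdot\nabla F}{F^2}
\]
forces $\nabla F\cdot\nabla F=0$. So in suitable orthonormal coordinates, $F$ is a positive multiple of $x_1+ix_2$, and
\[
\Sigma=\{x_1\cos x_n=x_2\sin x_n\}.
\]
Restoring the Euclidean factors removed in Section \ref{stack}, we have proved that $\lambda>0$ implies a). Clearly a) implies c). With Lemma \ref{gap}, this proves Theorem \ref{B}.\qed

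\section{The classification in dimension four}\label{four}

The two hypersurfaces in Theorem \ref{Cfour} do bound $\frac12$-domains \cite{MPS,CSU}. Conversely, let $\Omega\subset\R^4$ be a $\frac12$-domain, and assume that $\Sigma$ is not a hyperplane.

\subsection{The heat flow invariants}
Let $\gamma_k$ be the coefficient of $t^{k/2}$ in the small-time expansion of the Dirichlet heat flow through $\Sigma$. In any dimension, the coefficients computed from $\Omega_+$ and from $\Omega_-$ agree \cite[\S4]{BS}.

Let $\eta$ be the trace of the shape operator of the parallel hypersurfaces. On $\Sigma$, its normal derivatives are $\eta^{(j)}=j!\tr S^{j+1}$. On a minimal hypersurface, the formula for the operator $D_4$ in \cite[\S4.1]{BS} gives
\[
\gamma_2=-\tfrac18\eta''=-\tfrac14\tr S^3.
\]
This changes sign with $\nu$, so it vanishes. Hence the principal curvatures are $\kappa,-\kappa,0$, and all even normal derivatives of $\eta$ vanish on $\Sigma$.

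The computation of $\gamma_4$ in \cite[\S5.2]{BS} needs only this vanishing. Written in terms of $\eta'=|S|^2$ instead of the Gaussian curvature, it gives $\gamma_4=-\frac5{32}\dv(S\nabla|S|^2)$. This too changes sign with $\nu$. Since $\dv S=0$, we conclude that
\begin{equation}\label{divergence}
\langle S,\nabla^2|S|^2\rangle=0.
\end{equation}
In this section $\nabla$ is the connection of $\Sigma$.

\subsection{Proof of Theorem \ref{Cfour}}
Work on an open set where $\kappa\neq0$, and let $T$ be a unit field spanning $\ker S$. By Lemma \ref{fan}, its integral curves are pieces of complete straight lines contained in $\Sigma$.

Define $CX=-\nabla_XT$ on $T^\perp$. The Gauss and Codazzi equations give $\nabla_TC=C^2$ and $\nabla_TS=SC$. Thus $SC$ is symmetric and trace-free, so $C$ commutes with the rotations of $T^\perp$. Let $L$ be a complex field in $T^\perp$, parallel along $T$, with $L\cdot L=0$ and $L\cdot\overline L=1$. Then $CL=cL$ and $SL=\mu\overline L$ for complex functions $c,\mu$, and
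\[
Tc=c^2,\qquad T\mu=c\mu,\qquad\overline Lc=0,\qquad[L,\overline L]\cdot T=c-\bar c.
\]
The third identity is the Gauss equation $R(L,\overline L)T=0$.

For a function $w$ put $w_1=Lw$ and $w_{11}=\nabla^2w(L,L)$. The field $\nabla_LL$ is a multiple of $L$, so $(\bar c)_1=(\bar c)_{11}=0$. Commuting derivatives, and using $R(T,\cdot)=0$, we find
\[
Tw_1=(Tw)_1+cw_1,\qquad Tw_{11}=(Tw)_{11}+2cw_{11}+c_1w_1.
\]

Suppose that $\Im c\neq0$ on an open set. Along a line of $T$ with arclength $s$, we have $c=c_0/(1-sc_0)$, and $\mu$ is a nonzero constant multiple of $c$. Put $\ell=\log|S|^2$, so that $T\ell=c+\bar c$. Integrating the commutation formulas along the line gives, for some constant $b$,
\[
c_1=bc^3,\qquad c_{11}=3b^2c^5+\cdots,\qquad\ell_1=bc^2+\cdots,\qquad\ell_{11}=2b^2c^4+\cdots,
\]
where the dots are polynomials in $c$ of lower degree. Thus $\ell_{11}+\ell_1^2=p(c)$ for a polynomial $p(c)=3b^2c^4+\cdots$, and \eqref{divergence} reads
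\[
\bar\mu\,p(c)+\mu\,\overline{p(c)}=0.
\]
This is an identity between rational functions of $s$. If $b\neq0$, the first term has a pole of order four at the nonreal point $s=1/c_0$, where the second has at most a simple pole. So $b=0$ on every line, and $Lc=\overline Lc=0$ on our open set. But then
\[
0=[L,\overline L]c=(c-\bar c)c^2,
\]
a contradiction.

Hence $c$ is real. If $c_0\neq0$, then $|S|$ blows up at $s=1/c_0$, on a line contained in $\Sigma$. This is impossible, so $c=0$ and $T$ is a constant vector. By analyticity it is tangent to all of $\Sigma$. Thus $\Sigma=\Sigma'\times\R$, where $\Sigma'$ bounds a $\frac12$-domain in $\R^3$ and is not a plane. By Nitsche's theorem \cite{Ni}, in the form \cite[Theorem 1.2]{CSU}, $\Sigma'$ is a helicoid.\qed

\appendix

\section{Proof of Lemma \ref{measure}}

Let $v\leq0$ be plurisubharmonic on the polydisc of radius $2$. Suppose that $v\leq-1$ on a subset of $[-1,1]^n$ of measure at least $c$. Then $v\leq-c'$ on the unit polydisc, where $c'>0$ depends only on $c$ and $n$. For $n=1$ this is the two-constants theorem. The general case follows by Fubini's theorem, one variable at a time.

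Now let $\psi_j\to\psi$ be as in the lemma. By Hartogs' lemma, $\psi_j\leq\psi+o(1)$ locally uniformly. Suppose that, along a subsequence, $\psi_j<\psi-\eps$ on subsets of a fixed compact real cube whose measures are bounded below. Subdivide the cube into equal small cubes. Along a further subsequence, these sets occupy a fixed proportion of one small cube, and the proportion does not depend on the subdivision.

Let $\omega$ be the oscillation of $\psi$ on the doubled polydisc about this small cube. By the first paragraph, for large $j$,
\[
\psi_j\leq\psi+\omega+o(1)-c'\eps
\]
on the inner polydisc. For a fine subdivision we have $\omega<c'\eps/2$. This contradicts the convergence in $L^1_{\rm loc}$.\qed

\end{document}
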